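# Large deviations of nesting in the conformal loop ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa\in(8/3,8)$, we determine the large deviations of the nesting of $\mathrm{CLE}_\kappa$, viewed as a random function on the whole domain. When the loops carry independent signs, the rate function is the Coulomb gas action $\frac{\pi}{\kappa}\int|\nabla f|^2$, although the nesting field is Gaussian only for $\kappa=4$. For the unweighted loop count, it is the same energy restricted to functions without pits, and it is not convex. We also show that the thick points of the nesting field are the extreme nesting points of Miller, Watson and Wilson, and we compute the cost of entropic repulsion.

## 1 Introduction

For $\kappa\in(8/3,8)$, the conformal loop ensemble $\mathrm{CLE}_\kappa$ is a conformally invariant random family of nested loops in a simply connected domain [She09, SW12]. It describes the scaling limit of the interfaces of critical percolation [CN06], of the critical Ising model [BH19] and, by recent preprints, of the critical random-cluster models with $1\le q\le4$ [ADHLM26, OAI26].

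Many predictions about these loops come from the Coulomb gas method [Nie84]. One regards the loops as level lines of a height function $f$ with unit steps, and postulates that $f$ is governed by the action
$$\frac{\pi}{\kappa}\int|\nabla f|^2. \tag{1.1}$$
For $\kappa=4$ this is literally true, since $\mathrm{CLE}_4$ with independent signs produces the Gaussian free field (GFF) [MS, ASW19]. For other $\kappa$ the method uses complex weights, and (1.1) has no evident probabilistic meaning. We show that it is the exact large deviation rate function of the nesting.

### 1.1 Overview of main results

Let $D$ be a bounded simply connected domain. Give the loops of a $\mathrm{CLE}_\kappa$ in $D$ i.i.d. weights $\xi$ with a compactly supported law $\mu$ of mean $\bar\xi$. Let $\mathcal N_z(\varepsilon)$ be the number of loops surrounding $B(z,\varepsilon)$, let $\mathcal S_z(\varepsilon)$ be the sum of their weights, and set
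$$h_\varepsilon(z)=\mathcal S_z(\varepsilon)-\mathbb E\,\mathcal S_z(\varepsilon).$$
As $\varepsilon\to0$, $h_\varepsilon$ converges to a random distribution $h=h_0$, the *nesting field* [MWW15].

At a typical point, $\mathcal N_z(\varepsilon)\sim\nu\log(1/\varepsilon)$ for a constant $\nu=\nu(\kappa)$. Miller, Watson and Wilson [MWW16] computed the dimension of the set $\Phi^\mu_\alpha$ of points where $\mathcal S_z(\varepsilon)/\log(1/\varepsilon)\to\alpha$. Their starting point is the large deviations of the nesting at one point, which are those of a random walk. We find the large deviations of the entire field (Theorems 1.1 and 1.2), and then return to its extremes (Theorems 1.3 and 1.4).

### 1.2 Large deviations

Let $[-\alpha_-,\alpha_+]$ be the convex hull of $\operatorname{supp}\mu\cup\{0\}$. We say that $f\in H^1_0(D)$ has *no pits* if $f\ge0$ and, for every $t>0$, there is an open set $O_t\subset D$ with simply connected components such that $f\ge t$ a.e. on $O_t$ and $(f-t)^+\in H_0^1(O_t)$. For continuous $f\geq 0$, this means that the components of each set $\{f>t\}$ are simply connected.

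**Theorem 1.1.** *Let $\kappa\in(8/3,8)$ and $s>1$, and let $\varepsilon(M)\ge0$ tend to $0$ as $M\to\infty$. Then $h_{\varepsilon(M)}/M$ satisfies a large deviation principle in $H^{-s}(\mathbb C)$ with speed $M^2$. The rate function $I_\mu$, given by (4.2), is good and depends on $\mu$ only through $\alpha_\pm$.*

*(i) If $\alpha_+=\alpha_-=\alpha>0$, then*
$$I_\mu(f)=\frac{\pi}{\kappa\alpha^2}\int_D|\nabla f|^2\quad\text{for } f\in H^1_0(D),$$
*and $I_\mu=\infty$ elsewhere.*

*(ii) If $\alpha_+=\alpha>0$ and $\alpha_-=0$, the same formula holds when $f\in H_0^1(D)$ has no pits, and $I_\mu=\infty$ elsewhere.*

The choice $\varepsilon=0$ gives the nesting field, and $M=\log(1/\varepsilon)$ gives the normalization of [MWW16]. For example, in the unit disk the spatial average of $\mathcal N_z(\varepsilon)/\log(1/\varepsilon)$ exceeds $\nu+x$ with probability
$$\exp\big(-(8\pi^2x^2/\kappa+o(1))\log^2(1/\varepsilon)\big),$$
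while falling below $\nu-x$ has infinite cost at this speed. The rate function in (ii) is not convex, because a circle of overlapping bumps encloses a pit.

For $\kappa=4$ and fair signs, (i) is Schilder's theorem for the GFF. For other $\kappa$ the tails are not determined by the variance. With fair signs, (2.5) gives
$$\operatorname{Var}\mathcal S_z(\varepsilon)\sim\nu\log(1/\varepsilon),\qquad \nu=\frac{\kappa}{4\pi^2}\,\frac{\vartheta}{\tan\vartheta},\quad \vartheta=\pi\Big|1-\frac4\kappa\Big|,$$
and mollifications of $h$ have the same variance asymptotics by Proposition 3.8(ii). The Gaussian field with action (1.1) has coefficient $\kappa/4\pi^2$. So this nesting field is not Gaussian when $\kappa\ne4$.

The simplest instance of the principle is a sharp form of the length–area inequality for loops. Write $\operatorname{cap}(A;D)$ for the condenser capacity.

**Theorem 1.2.** *For every closed Jordan domain $A\subset D$,*
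$$\lim_{m\to\infty}\frac1{m^2}\log\mathbb P[\text{at least } m \text{ loops surround } A]=-\frac\pi\kappa\operatorname{cap}(A;D).$$

Tails of order $e^{-cm^2}$ were found for percolation crossings by Aizenman [Aiz97]. Cardy predicted the constants for percolation crossings [Car98] and for the $O(n)$ model on an annulus [Car06]. For $\kappa\le4$, Ang, Remy and Sun [ARS] obtained the exact law of the modulus between a loop and the boundary, which is the closest rigorous relative of Theorem 1.2. In the same range, Bai and Wan [BW23] proved superexponential decay of crossing numbers. None of these results is used here.

Here is the idea of the proof. Deep nesting forces each loop to run close to the previous one. While such a loop is traced, the Loewner driving function makes a full turn in a short time, and its Brownian cost produces the constant $\pi/\kappa$. The main difficulty is to show that nothing else contributes. Long thin loops are excluded by a two-point estimate in the hyperbolic metric. The infinitely many small loops are controlled by an induction on area and by a BMO bound along the exploration tree.

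### 1.3 Extremes

The sets $\Phi^\mu_\alpha$ are defined by counting loops, whereas thick points of a distribution are defined by mollification. Fix $\psi\in C_c^\infty(\mathbb D)$ with $\int\psi=1$, and let $\bar h_\varepsilon(z)=\langle h,\varepsilon^{-2}\psi((\cdot-z)/\varepsilon)\rangle$.

**Theorem 1.3.** *There is a constant $C$ such that almost surely, for every compact $K\subset D$ and all small enough $\varepsilon$,*
$$\sup_{z\in K}|\bar h_\varepsilon(z)-h_\varepsilon(z)|\le C\sqrt{\log(1/\varepsilon)}.$$
*In particular, simultaneously for all $\alpha$, the set of $z$ with $\bar h_\varepsilon(z)/\log(1/\varepsilon)\to\alpha-\nu\bar\xi$ equals $\Phi^\mu_\alpha$.*

Thus the spectrum computed in [MWW16] is the thick point spectrum of the nesting field. For $\kappa=4$ and fair signs, the equality of these sets is due to Aru, Papon and Powell [APP23].

Our last theorem combines the Gaussian constant $\pi/\kappa$ with the non-Gaussian extremes. For fair signs, let $\chi$ be the largest $\alpha$ allowed by the spectrum of [MWW16]; see (5.1).

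**Theorem 1.4.** *Let the weights be fair signs, and let $A\subset D$ be a closed Jordan domain. Then*
$$\lim_{\varepsilon\to0}\frac{\log\mathbb P[\mathcal S_z(\varepsilon)\ge0\text{ for all }z\in A]}{\log^2(1/\varepsilon)}=-\frac\pi\kappa\,\chi^2\operatorname{cap}(A;D).$$

For $\kappa=4$ we have $\chi=2/\pi$, and this is the continuum counterpart of the theorem of Bolthausen, Deuschel and Giacomin [BDG01]. We follow their strategy, with Theorem 1.1 in place of Gaussian estimates.

### Outline

Section 2 recalls facts about conformal maps and CLE. Section 3 contains the probabilistic estimates and proves Theorem 1.2. In Section 4 we prove the upper and lower bounds of Theorem 1.1 and identify the rate function. Section 5 proves Theorems 1.3 and 1.4.

## 2 Preliminaries

### 2.1 Conformal geometry

For a simply connected domain $U$, let $d_U$ be the hyperbolic distance (of curvature $-1$), $\mathcal B_U(z,R)$ the closed hyperbolic ball, and $G_U=\log\coth(d_U/2)$ the Green function. Hyperbolic balls shrink when the domain shrinks. Koebe's theorems give
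$$\operatorname{dist}(z,\partial U)\le \operatorname{CR}(z;U)\le4\operatorname{dist}(z,\partial U),\qquad |w-z|\le(e^{2d_U(z,w)}-1)\operatorname{dist}(z,\partial U). \tag{2.1}$$
Convergence of domains containing a given point is meant in the Carathéodory sense. We write $|\cdot|$ for area.

For a closed Jordan domain $A\subset U$, $\operatorname{cap}(A;U)$ is the minimum of $\int|\nabla u|^2$ over $u\in H^1_0(U)$ with $u=1$ on $A$. It is continuous under exhaustion of $A$ or $U$ from inside. With $\mathcal E_U(\omega)=\iint G_U\,d\omega\,d\omega$, we have
$$\frac{2\pi}{\operatorname{cap}(A;U)}=\min\{\mathcal E_U(\omega):\omega\text{ a probability measure on }A\}. \tag{2.2}$$
The minimizer is the equilibrium measure, whose potential is constant on $A$.

Let $g_t:D_t\to\mathbb D$ be a radial Loewner chain in $\mathbb D$ driven by $e^{iW_t}$. For a signed measure $\omega$ of finite energy with compact support in $D_t$, Hadamard's formula reads
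$$\mathcal E_{D_t}(\omega)=\mathcal E_{\mathbb D}(\omega)-\int_0^t\rho^\omega_s(W_s)^2\,ds,\qquad \rho^\omega_s(x)=\int\frac{1-|g_s(z)|^2}{|e^{ix}-g_s(z)|^2}\,\omega(dz). \tag{2.3}$$
Let $\mathcal R_K$ be the set of $2\pi$-periodic $C^1$ functions $\rho$ with $\int_0^{2\pi}\rho=2\pi$, $1/K\le\rho\le K$ and $|\rho'|\le K$. Suppose $\omega$ is a probability measure and $|g_t|\le r<1$ on its support. Then $\rho_s^\omega\in\mathcal R_K$ and $|\rho^\omega_s-\rho^\omega_0|\le Ks$ for $s\le t$, with $K=K(r)$.

### 2.2 The exploration of CLE

Let $U_z^k$ be the component containing $z$ of the complement of the $k$th loop around $z$, and let $U_z^0=D$. We call these domains the *cells of generation $k$*. A cell $V$ of positive generation inherits the weight $\xi_V$ of its loop. When $\kappa>4$, one loop produces many cells. We use conformal invariance and the following known properties.

**(P1) Renewal.** If cells are revealed from the outside in, and we stop at a family of disjoint cells, then these contain conditionally independent weighted CLEs.

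**(P2) Branches** [She09, SSW09]. The cells around $z$ are produced by a radial Loewner chain $(D^z_t)$ with continuous driving function $W$ and $\operatorname{CR}(z;D_t^z)=e^{-t}\operatorname{CR}(z;D)$. The inner side of the loop being traced is a boundary arc, whose harmonic measure from $z$ we denote by $\theta_t/2\pi$. The process $\theta$ is a diffusion started from $0$ and instantaneously reflected there. During each excursion, the chain is a chordal $\mathrm{SLE}_\kappa$ between the ends of this arc, and
$$d\theta=\sqrt\kappa\,d\beta+\frac{\kappa-4}2\cot(\theta/2)\,dt,\qquad \pm dW=d\theta-\cot(\theta/2)\,dt. \tag{2.4}$$
Here $\beta$ is a Brownian motion and the sign is constant on the excursion. At the hitting time $T$ of $2\pi$ we have $D^z_T=U_z^1$, and $\theta$ restarts from $0$. For $\lambda<1-\frac2\kappa-\frac{3\kappa}{32}$,
$$\Lambda_\kappa(\lambda):=\log\mathbb Ee^{\lambda T}=\log\frac{-\cos(4\pi/\kappa)}{\cos\big(\pi\sqrt{(1-4/\kappa)^2+8\lambda/\kappa}\big)}, \tag{2.5}$$
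and $\nu=1/\mathbb ET$.

**(P3) Branching** [She09]. Branches towards different points agree until the points are separated, and then continue conditionally independently.

**(P4) Markov property.** In the strip $\mathbb R\times(0,\pi)$ there is a segment $I$ with the following property. Let $I^*$ be the closure of the union of $I$ and the outermost loops meeting $I$. Given these loops, the remaining loops form independent CLEs in the components of the complement of $I^*$. With positive probability, $I^*$ is bounded and separates the two ends of the strip.

For $\kappa\le4$, one takes a vertical crosscut in (P4) [SW12]. For $\kappa>4$, one takes a boundary interval from which a loop reaches the opposite side with positive probability, and uses [She09, Theorem 5.4] with [MS16, MS17].

From now on we scale the weights so that $|\xi|\le1$. Constants $C,c>0$ may depend on $\kappa$.

## 3 CLE estimates

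### 3.1 Nesting estimates

In this subsection the domain is $\mathbb D$ and the target is $0$. We first compute the cost of tracing one loop quickly.

**Lemma 3.1.** *Let $Q=\int_0^T\rho(W_s)^2ds$. For each $K$, uniformly in $\rho\in\mathcal R_K$,*
$$\lim_{t\to0}t\log\mathbb P[Q\le t]=-2\pi^2/\kappa.$$

*Proof.* Fix a small $\delta>0$. A *trial* starts at a time $\sigma$ when $\theta=\delta$, and ends at the next time $\tau$ when $\theta\in\{\delta/2,2\pi-\delta\}$. It succeeds in the second case. For $s\in[\sigma,\tau]$ set
$$Q_s=\int_\sigma^s\rho(W)^2,\qquad N_s=\sqrt\kappa\int_\sigma^s\rho(W)\,d\beta .$$
The drifts in (2.4) are bounded during a trial. Itô's formula therefore gives
$$N_s=\pm\int_{W_\sigma}^{W_s}\rho+O(Q_s),\qquad \theta_s-\delta=\pm(W_s-W_\sigma)+O(Q_s), \tag{3.1}$$
with constants depending on $\delta$ and $K$.

On success with $Q_\tau\le t$, the martingale $N$ reaches $2\pi-2K\delta-O(t)$ with quadratic variation at most $\kappa t$. This has conditional probability at most
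$$\exp\big(-(2\pi-2K\delta-O(t))^2/2\kappa t\big).$$
The first success occurs before $T$, and the number of trials needed is geometric. Letting $t\to0$ and then $\delta\to0$ gives the upper bound.

For the lower bound, let $b=2\pi/\kappa t$. Tilt the first trial by $\exp(bN-\kappa b^2Q/2)$, stopped at $\tau$ or when $Q_s=t$. Under the tilted law, $N_s=2\pi Q_s/t+\hat N_s$, where $\sup|\hat N|\to0$ in probability. By (3.1), with probability tending to $1$, $\theta$ does not fall to $\delta/2$, and it reaches $2\pi-\delta$ before $Q_s$ reaches $t$. The log density is $b\hat N+\kappa b^2Q/2\le(2\pi^2/\kappa+o(1))/t$. So under the original law, the first trial succeeds with $Q_\tau\le t$ with conditional probability at least $\exp(-(2\pi^2/\kappa+o(1))/t)$.

It remains to control the two ends of the loop. Write $T=H_1+H_2+H_3$, cutting at the hitting times of $\delta$ and $2\pi-\delta$. These pieces are independent. Let $\lambda=\kappa b^2/2$. By (2.5), $\mathbb Ee^{-\lambda T}=e^{-2\pi b+O(1)}$. The upper bound above, with $\rho\equiv1$, gives $\mathbb Ee^{-\lambda H_2}\le e^{-(2\pi-2\delta+o(1))b}$. Hence $\mathbb Ee^{-\lambda H_i}\ge e^{-3\delta b}$ for $i=1,3$ and small $t$, and so
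$$\mathbb P[H_i\le4\delta t/\pi]\ge e^{-3\delta b}-e^{-4\delta b}\ge e^{-4\delta b}.$$
On the intersection of these three events, $Q\le(1+8K^2\delta/\pi)t$. Now let $\delta\to0$. ∎

**Proposition 3.2.** *Let $x,R>0$. As $m\to\infty$:*

*(i) $\mathbb P[\operatorname{cap}(\mathcal B_{U_0^m}(0,R);\mathbb D)\ge x]\le\exp(-(\pi x/\kappa+o(1))m^2)$;*

*(ii) $\mathbb P[A\subset U_0^m]\ge\exp(-(\pi x/\kappa+o(1))m^2)$, uniformly over closed Jordan domains $A\ni0$ with $\operatorname{cap}(A;\mathbb D)\le x$.*

*Proof.* (i) Let $\omega$ be a probability measure of finite energy. Let $E_k$ be the event that $\operatorname{supp}\omega\subset\mathcal B_{U^k_0}(0,R+1)$. These events decrease in $k$. On $E_k$, put $\Delta_k=\mathcal E_{U_0^{k-1}}(\omega)-\mathcal E_{U_0^k}(\omega)$.

By (2.3), on $E_1\cap\{\Delta_1\le t\}$ we have $T\le K^2t$ and $\int_0^T\rho_0^\omega(W)^2\le t+O(t^2)$. Lemma 3.1 then shows that $\mathbb E[e^{q/\Delta_1};E_1]\le C$ for each $q<2\pi^2/\kappa$, with $C$ independent of $\omega$. On $E_m$, the Cauchy–Schwarz inequality gives $\sum_{k\le m}1/\Delta_k\ge m^2/\mathcal E_{\mathbb D}(\omega)$. By renewal,
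$$\mathbb P[E_m]\le C^m\exp(-qm^2/\mathcal E_{\mathbb D}(\omega)). \tag{3.2}$$

Now consider all sets $A=\mathcal B_U(0,R)$ with $0\in U\subset\mathbb D$ and $\operatorname{cap}(A;\mathbb D)\ge x$. For these, $\operatorname{CR}(0;U)$ is bounded below. By Koebe's theorem there is thus $r>0$ such that $\mathcal B_U(0,R+1)$ contains the $r$-neighborhood of $A$. Choose a finite $r$-net of this family in the Hausdorff metric, and apply (3.2) to the equilibrium measure of each of its members. By (2.2), each has energy at most $2\pi/x$. This proves (i).

(ii) Write $L(A;U)=2\pi/\operatorname{cap}(A;U)$, and fix $L_0,\eta>0$. We claim that for small $t$, uniformly over $A\ni0$ with $L(A;\mathbb D)\ge L_0$,
$$\mathbb P\big[A\subset U_0^1,\ L(A;U_0^1)\ge L(A;\mathbb D)-(1+2\eta)t\big]\ge e^{-(2\pi^2/\kappa+\eta)/t}.$$

By Grötzsch's theorem, $A$ lies in a compact subset of $\mathbb D$ depending only on $L_0$. Let $\omega$ be its equilibrium measure, and work on the event $Q\le t$ of Lemma 3.1 with $\rho=\rho_0^\omega$. Then $T=O(t)$, so $g_T(A)$ also lies in a fixed compact set.

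Let $\omega+\omega'$ be any probability measure on $A$ of finite energy. The function $\rho_s^{\omega'}$ is the normal derivative of a potential which is harmonic near $\partial\mathbb D$, vanishes on $\partial\mathbb D$, and has Dirichlet energy at most $2\pi\mathcal E_{\mathbb D}(\omega')$. Hence $|\rho_s^{\omega'}|^2\le C\mathcal E_{\mathbb D}(\omega')$. Since the potential of $\omega$ is constant on $A$, (2.3) gives
$$\mathcal E_{U_0^1}(\omega+\omega')\ge L(A;\mathbb D)-(1+\eta)\int_0^T\rho_s^\omega(W_s)^2ds+\big(1-C(1+\eta^{-1})T\big)\mathcal E_{\mathbb D}(\omega').$$
The last term is nonnegative for small $t$, so the claim follows from (2.2).

Apply the claim $m$ times with $L_0=2\pi\eta/x$ and $(1+2\eta)t=(1-\eta)2\pi/(xm)$. Then let $\eta\to0$. ∎

*Proof of Theorem 1.2.* The lower bound is (ii). For the upper bound, fix $z\in\operatorname{int}A$. If $A\subset U_z^m$, then $\mathcal B_{U_z^m}(z,R)\supset\mathcal B_{\operatorname{int}A}(z,R)$. The capacity of the latter set in $D$ tends to $\operatorname{cap}(A;D)$ as $R\to\infty$. Now apply (i). ∎

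### 3.2 Regularity of cells

The next lemma rules out long thin cells. The linear dependence of the exponent on the distance is essential.

**Lemma 3.3.** *For every $d_0>0$ there are $C,c>0$ such that, for a CLE in any $U$ and any points with $d=d_U(z,w)\ge d_0$,*
$$\mathbb P[w\in U_z^m]\le C^me^{-cm^2d}\qquad\text{for all }m\geq 0.$$

*Proof.* Follow the branch towards $z$. Until $w$ is separated from $z$, let $d_t$ be their hyperbolic distance in $D_t^z$; it is increasing. Let $E=\{w\in U_z^1\}$ and $\Delta=d_T-d$. It suffices to prove
$$\mathbb E[e^{-\lambda\Delta};E]\le Ce^{-c_1(1+\sqrt\lambda)d}\qquad\text{for all }\lambda\ge0. \tag{3.3}$$
Indeed, the lemma then follows by induction on $m$, taking $\lambda=c(m-1)^2$ and $c=\min(c_1,c_1^2/4)$.

During an excursion of $\theta$, use chordal coordinates in the upper half-plane, with the tip at $0$, the other end of the marked arc at $\infty$, and capacity time $u$. Let $Z_1,Z_2$ be the images of $z,w$. After a reflection, $\arg Z_j$ is $\pi$ times the harmonic measure of the marked arc.

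Let $r_j=\log\tan(\frac12\arg Z_j)$ be the signed hyperbolic distance from $Z_j$ to the imaginary axis, and let $X=r_1+r_2$. Then $r_1=\log\tan(\theta/4)$ and $|r_1-r_2|\le d_t$. So on $E$, the process $X$ is continuous with values in $[-\infty,\infty]$, equals $-\infty$ when $\theta=0$, and equals $+\infty$ at time $T$.

From $dZ_j=2\,du/Z_j-\sqrt\kappa\,d\beta$ we obtain
$$dr_j=\frac{\sqrt\kappa\,d\beta}{|Z_j|}+\Big(4-\frac\kappa2\Big)\frac{\tanh r_j}{|Z_j|^2}\,du,\qquad d\log\sinh^2\frac{d_t}2=\frac{2|Z_1-\bar Z_2|^2}{|Z_1Z_2|^2}\,du. \tag{3.4}$$
Using $\cosh^2(d_t/2)=|Z_1-\bar Z_2|^2/(4\operatorname{Im}Z_1\operatorname{Im}Z_2)$, we also have
$$\frac{(|Z_1|+|Z_2|)^2}{|Z_1-\bar Z_2|^2}=1+\frac{\sinh^2(X/2)}{\cosh^2(d_t/2)}.$$
Introduce the clock $dv=(|Z_1|^{-1}+|Z_2|^{-1})^2du$. In this clock, $X$ is $\sqrt\kappa$ times a Brownian motion plus a drift bounded by $3$. By the last two displays,
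$$d_t\text{ grows at rate at least }c_0=\tanh(d_0/2)\text{ in the clock }v\text{ whenever }|X|\le d_t. \tag{3.5}$$

On $E$, the process $X$ must leave $(-d,d)$ after its first zero. The processes $\exp(\pm bX-(\kappa b^2/2+3b)v)$ are supermartingales. Choosing $b>0$ with $\kappa b^2/2+3b=c_0\lambda$, we get $\mathbb E[e^{-\lambda\Delta};E]\le2e^{-bd}$. This proves (3.3) for $\lambda\ge1$.

For $\lambda<1$ we need $\mathbb P[E]\le Ce^{-cd}$. Consider the excursions during which $X$ reaches $-d_t/2$, and let $\sigma_i$ be the first time this happens in the $i$th of them. At time $\sigma_i$, one of the $r_j$ is at most $-d_{\sigma_i}/4$. By (3.4), $r_j$ has scale function $\int_{-\infty}^r\cosh^{1-8/\kappa}$. So it reaches $0$ during this excursion with probability at most $Ce^{-c_2d_{\sigma_i}}$, where $c_2=(8/\kappa-1)/4$.

Between $\sigma_i$ and $\sigma_{i+1}$, the process $X$ must move by $d_0/2$, and until it does so (3.5) applies. Hence there is $q<1$ with
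$$\mathbb E[e^{-c_2d_{\sigma_i}};\sigma_i<\infty]\le q^{i-1}e^{-c_2d}.$$
On $E$, both $r_j$ reach $0$ during the last excursion. Summing over $i$ completes the proof. ∎

Fubini's theorem and Markov's inequality give the following consequence.

**Corollary 3.4.** *For a CLE in a bounded domain $U$, and for $R\ge1$ and $y>0$,*
$$\mathbb P\big[|U_z^m\setminus\mathcal B_U(z,R)|\ge y\big]\le y^{-1}|U|\,C^me^{-cm^2R}.$$

The lower bound will require steering and splitting cells at bounded cost.

**Lemma 3.5.** *Let $\Omega\subset D$ be simply connected, and consider a CLE in a domain $U$ with $\Omega\subset U\subset D$. The following hold with probability bounded below uniformly in $U$.*

*(i) For fixed $z\in\Omega$, the cell $U_z^1$ lies in a prescribed neighborhood of $\Omega$.*

*(ii) Let $A',A''\subset\Omega$ be disjoint closed Jordan domains. One can reveal some loops of the first two generations, leaving independent CLEs in disjoint domains, so that $A'$ and $A''$ lie in two different ones of these domains.*

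*Proof.* (i) We first show that for a CLE in $\mathbb D$, the law of $U_0^1$ has full support. By Loewner's theorem it suffices to approximate the complement of a simple slit, with driving function $w$ on $[0,t_0]$.

With positive probability, $\theta$ reaches $\pi$ at a very small time $\sigma$. A simple slit does not swallow the boundary point opposite to its base. So if $W_{\sigma+\cdot}-W_\sigma$ stays close to $w-w(0)$, the second equation of (2.4) keeps $\theta$ in a compact subset of $(0,2\pi)$. There the drift of $W$ is bounded, so by Girsanov's theorem this happens on $[0,t_0]$ with positive probability. With positive probability the loop then closes in a very short time.

The short initial and final stretches give conformal maps close to the identity. So the support contains a rotation of the slit domain, and by rotation invariance it contains the slit domain itself.

For uniformity, take a sequence $U_n$ and normalized conformal maps $g_n:(U_n,z)\to(\mathbb D,0)$. A subsequence converges on $\Omega$ to a univalent map $g$. For large $n$, the map $g_n^{-1}$ sends a fixed neighborhood of $g(\Omega)$ into the prescribed neighborhood of $\Omega$. So the probabilities cannot tend to $0$.

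(ii) Join disjoint Jordan neighborhoods of $A'$ and $A''$ by a thin channel in $\Omega$. In the resulting domain, $A'$ and $A''$ have hyperbolic diameter less than a fixed $R$, and their distance exceeds any given $d$ if the channel is thin enough. By (i), with probability bounded below, they lie in a first generation cell with the same properties.

Map this cell to the strip so that $A'$ and $A''$ lie in the hyperbolic $R$-balls about $\mp d'/2+i\pi/2$, for some $d'\ge d$. For $d$ large, (P4) separates them with probability bounded below. ∎

### 3.3 Small scales

Write $|V|_*=|V\cap\mathbb D|$. For a loop $\mathcal L$, write $|\mathcal L|_*$ for the sum of $|V|_*$ over its cells. Let $\Psi(y)=\min(y,y^2)$.

**Lemma 3.6.** *Consider a CLE in a domain $U\not\supset B(0,2)$, and let $a=|U|_*$. For $x\ge0$ and integers $n\ge0$,*
$$\log\mathbb E\exp\Big(x\sum_{V:\,|V|_*>2^{-n}a}|V|_*\Big)\le C(x^2a^2+nxa), \tag{3.6}$$
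$$\log\mathbb E\exp\Big(\sum_{\mathcal L}\Psi(x|\mathcal L|_*)\Big)\le Cx^2a^2, \tag{3.7}$$
*where the first sum is over cells of positive generation.*

*Proof.* For $z\in U\cap\mathbb D$ we have $\operatorname{dist}(z,\partial U)\le3$, and so $a\ge c\operatorname{dist}(z,\partial U)^2$. By (2.1), there is a universal $d_0>0$ with $|\mathcal B_U(z,d_0)|\le a/4$.

Call a cell *heavy* if $|V|_*>a/2$, and let $L$ be the first generation with no heavy cell. In a heavy cell, the pairs of points of $\mathbb D$ at $d_U$-distance at least $d_0$ have measure at least $a^2/8$. Lemma 3.3 therefore gives $\mathbb P[L>k]\le8C^ke^{-ck^2}$. Hence
$$\log\mathbb Ee^{yL}\le C_1(y^2+y)\qquad\text{for }y\ge0.$$

Stop at the maximal cells which are not heavy. Their areas $a_i=|V_i|_*$ satisfy $\sum a_i\le a$ and $\sum a_i^2\le a^2/2$. The cells and loops revealed so far contribute at most $Lxa$ to (3.6) and at most $L\Psi(xa)$ to (3.7). By renewal, (3.6) follows by induction on $n$, with $C=2C_1$.

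Since $\Psi(y)^2+\Psi(y)\le2y^2$, the same induction gives (3.7), with $C=4C_1$, for the loops revealed in any finite number of such halvings. We conclude by monotone convergence. ∎

This controls centered weights and an excess of loops. A deficit of loops needs a different argument.

Let $D$ be any simply connected proper domain, and let $0<\varepsilon\le\delta\le4$. Follow the branch towards $z$ while the conformal radius lies in $[\varepsilon,\delta)$. We also allow the branch to be stopped when it first completes a cell of area at most a given number. Let $k_z$ be the number of cells completed during this period, and let $\ell_z$ be its duration.

**Lemma 3.7.** *For $|\varphi|\le\mathbf 1_{\mathbb D}$ and $p\ge2$,*
$$\|\langle k-\nu\ell,\varphi\rangle\|_{L^p}\le\|\varphi\|_1+Cp\,\delta^c.$$

*Proof.* Let $u(\theta)$ be the expected time for the diffusion to reach $2\pi$ from $\theta$. Then $0=u(2\pi)\le u\le u(0)=1/\nu$. With $b=2-8/\kappa\in(-1,1)$,
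$$u'(\theta)=-\frac2\kappa\sin^{-b}(\theta/2)\int_0^\theta\sin^b(x/2)\,dx.$$
Hence $|u'(\theta)|\le C/(2\pi-\theta)$ and $u(\theta)\le C(2\pi-\theta)^{1-b}$. Along the branch towards $z$, the process
$$Y^z_t=\#\{\text{cells completed by time }t\}-\nu t-\nu u(\theta^z_t)$$
is a continuous martingale. Its increment over our period differs from $k_z-\nu\ell_z$ by at most $1$.

Apply Itô's formula to $F(u(\theta))$, where $F''=\mathbf 1_{[0,y]}$ and $F(0)=F'(0)=0$. The jumps of this process are positive. It follows that, from any state, the expected quadratic variation accumulated by $Y^z$ in unit time while $u(\theta^z)\le y$ is at most $Cy$. In particular, it is at most $C$ in total, and at most $C\eta^{1-b}$ while $\theta^z>2\pi-\eta$. None is accumulated while $\theta^z=0$, by the occupation time formula.

Cut $[\varepsilon,\delta)$ into windows contained in dyadic intervals $[r/2,r]$. Let $\tilde Y^z$ be the part of $Y^z$ accumulated during our period in one window. Take points $z_1,\dots,z_n\in\mathbb D$, with $\tilde Y^z=0$ for $z\notin D$. Run their branches one after another, each until the conformal radius is $\varepsilon$, using (P3). Every $\tilde Y^{z_i}$ is a continuous martingale in the resulting filtration.

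The martingales of two points $z,w$ move together only before the points are separated. During an excursion, in the coordinates of Lemma 3.3,
$$d\langle\theta^z,\theta^w\rangle=4\kappa\operatorname{Im}(1/Z_1)\operatorname{Im}(1/Z_2)\,du=-\kappa\,dG_{D^z_t}(z,w).$$
Suppose $r$ is small and $|z-w|\ge\sqrt r$. Inside the window, (2.1) gives $G_{D_t^z}(z,w)\le Cr^{1/4}$. So the total variation of $\langle\tilde Y^z,\tilde Y^w\rangle$ accumulated while both angles are at most $2\pi-\eta$ is at most $C\eta^{-2}r^{1/4}$. By the Kunita–Watanabe inequality, the rest has conditional expectation at most $C\eta^{(1-b)/2}$. With $\eta=r^{1/16}$, we conclude that at every stopping time the expected remaining variation is at most $Cr^c$. For all other pairs it is at most $C$.

Let $q_n$ be the fraction of pairs $(i,j)$ with $|z_i-z_j|<\sqrt r$. We have shown that the martingale $n^{-1}\sum_i\varphi(z_i)\tilde Y^{z_i}$ has BMO norm at most $C(r^c+q_n)^{1/2}$. By the John–Nirenberg inequality [Kaz94, Chapter 2], the $L^p$ norm of a continuous martingale started at $0$ is at most $Cp$ times its BMO norm.

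Now sum over the windows, take the $z_i$ independent and uniform in $\mathbb D$, and let $n\to\infty$. Since $\lim q_n\le r$, the law of large numbers and Fatou's lemma give the result. ∎

By (2.1), $\mathcal N_z(\varepsilon)$ lies between the numbers of cells of positive generation around $z$ with conformal radius at least $4\varepsilon$ and at least $\varepsilon$. The martingale $Y^z$ thus shows that
$$\mathbb E\mathcal N_z(\varepsilon)=\nu\log^+(\operatorname{CR}(z;D)/\varepsilon)+O(1). \tag{3.8}$$
Let $\mathcal S^\circ(\varepsilon)$ be the weighted count for the centered weights $\xi-\bar\xi$. Apply Lemma 3.7 to $[\varepsilon,\delta)$ with $\varphi$, and to $[\varepsilon,4\varepsilon)$ and $[\delta,4\delta)$ with $|\varphi|$. For $\varepsilon\le\delta\le1$ we obtain
$$h_\varepsilon=\bar\xi\big(\mathcal N(\delta)-\mathbb E\mathcal N(\delta)\big)+\mathcal S^\circ(\varepsilon)+X,\qquad\|\langle X,\varphi\rangle\|_{L^p}\le C\|\varphi\|_1+Cp\,\delta^c. \tag{3.9}$$

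For $M\ge2$ and a random function $X$, define
$$\|X\|_{(M)}=\sup_{|\varphi|\le\mathbf 1_{\mathbb D}}\|\langle X,\varphi\rangle\|_{L^{M^2}}.$$
Minkowski's inequality in Fourier space shows that for $s>1$, the $L^{M^2}$ norm of $\|X\mathbf 1_{\mathbb D}\|_{H^{-s}}$ is at most $C_s\|X\|_{(M)}$. Hence
$$\mathbb P\big[\|X\mathbf 1_{\mathbb D}\|_{H^{-s}}>y\big]\le\big(C_s\|X\|_{(M)}/y\big)^{M^2}. \tag{3.10}$$
Given $a>0$, call a cell *large* if its area exceeds $a$. Define the coarse field
$$F_a=\sum_{V\text{ large, of positive generation}}\xi_V\mathbf 1_V.$$

**Proposition 3.8.** *(i) If $D\subset\mathbb D$ and $0<\varepsilon(M)\to0$, then*
$$\limsup_{M\to\infty}M^{-1}\|h_{\varepsilon(M)}-F_a\|_{(M)}\le C\sqrt a.$$
*(ii) If $D\supset B(0,2)$, then $\|h_\varepsilon-h_2(0)\|_{(M)}\le CM$ for all $M\ge2$ and $0<\varepsilon\le1$.*

*Proof.* Take $\delta=\max(\varepsilon,M^{-2/c})$ in (3.9), so that $\|X\|_{(M)}\le C$.

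(i) Since $\mathbb E\mathcal N_z(\delta)\le C\log M$, it remains to compare $\bar\xi\mathcal N(\delta)+\mathcal S^\circ(\varepsilon)$ with $F_a$. Stop at the maximal cells which are not large. They are disjoint, so their own contribution is bounded.

Let $Y$ be the contribution of the loops inside these cells to $\langle\mathcal N(\delta),\varphi\rangle$ or to $\langle\mathcal S^\circ(\varepsilon),\varphi\rangle$. In the first case, use (3.6) with $n=O(\log M)$, since only cells containing a ball of radius $\delta$ count. In the second case, use (3.7) and $\log\mathbb Ee^{y(\xi-\bar\xi)}\le\Psi(2|y|)$. By renewal, both give
$$\log\mathbb Ee^{x|Y|}\le C(1+x^2a+x\log M).$$
We have $|Y|^p\le(p/x)^pe^{x|Y|}$. With $p=M^2$ and $x=M/\sqrt a$, this gives $\|Y\|_{L^{M^2}}\le CM\sqrt a$ for large $M$.

The contribution of the large cells differs from $F_a(z)$ by at most $3n_z$, where $n_z$ counts the large cells containing $z$ but not $B(z,\delta)$. Let $V$ be the first cell around $z$ which does not contain this ball, and define $R$ by $e^{2R}\delta=\sqrt{a/2\pi}$. By (2.1), $|\mathcal B_V(z,R)|\le a/2$. So Corollary 3.4 gives
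$$\mathbb P[n_z>m]\le(C/a)\,C^me^{-cm^2R}. \tag{3.11}$$
Since $R\to\infty$, we get $\|n_z\|_{L^{M^2}}=o(M)$ uniformly in $z$. This proves (i).

(ii) The cells containing $B(0,2)$ contribute exactly $\mathcal S_0(2)$ to $\bar\xi\mathcal N(\delta)+\mathcal S^\circ(\varepsilon)$ on $\mathbb D$. By (3.8), $\mathbb E\mathcal N_z(\delta)-\mathbb E\mathcal N_0(2)=O(\log M)$ for $z\in\mathbb D$. Stop at the maximal cells which do not contain $B(0,2)$, and bound the contribution of the loops inside them as above, with $x=M$. ∎

**Remark 3.9.** In [MWW15], $\langle h_\varepsilon,\varphi\rangle$ is shown to converge for each $\varphi\in C_c^\infty(D)$. For $D\subset\mathbb D$, (3.9) and Lemma 3.6 show that $(h_\varepsilon)$ is tight in $H^{-s}(\mathbb C)$ for every $s>1$. With dominated convergence, they also show that a thin neighborhood of $\partial D$ makes a small contribution to $\langle h_\varepsilon,\varphi\rangle$ in $L^2$, uniformly for small $\varepsilon$. So $h_\varepsilon\to h$ in probability in $H^{-s}(\mathbb C)$. The case $\varepsilon=0$ of Theorem 1.1 therefore follows from the case of positive $\varepsilon(M)$ decaying fast enough.

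## 4 The large deviation principle

By scaling we assume $D\subset\mathbb D$. A *ring* is a pair $(A,\Omega)$, where $A$ is a closed Jordan domain contained in a Jordan domain $\Omega$ with $\bar\Omega\subset D$. Its potential $u$ equals $1$ on $A$, equals $0$ off $\Omega$, and is harmonic in between. Rings are *disjoint* if the sets $\bar\Omega\setminus\operatorname{int}A$ are disjoint.

A *ring function* is a finite sum $f=\sum y_iu_i$ over disjoint rings, with $y_i\ne0$. Its cost is
$$J(f)=\frac\pi\kappa\sum_ib_i^2\operatorname{cap}(A_i;\Omega_i),\qquad b_i=\frac{|y_i|}{\alpha_{\operatorname{sgn}y_i}}\in(0,\infty]. \tag{4.1}$$
Thus $b_iM$ is the least number of loops that can produce a step of height $y_iM$. Define
$$I_\mu(f)=\inf\Big\{\liminf_nJ(f_n):\ f_n\text{ ring functions},\ f_n\to f\text{ in }H^{-s}\Big\}. \tag{4.2}$$
Since $J(f)\ge\pi\kappa^{-1}\max(\alpha_+,\alpha_-)^{-2}\int|\nabla f|^2$, the level sets of $I_\mu$ are bounded in $H^1_0(D)$ and compact in $L^2$.

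### 4.1 Upper bound

**Proposition 4.1.** *Fix $a,t,x>0$. Except with probability $e^{-(x+o(1))M^2}$, there is a ring function $f$ with $J(f)\le x$ and $\|F_a/M-f\|_1\le t$.*

*Proof.* *Step 1: Reductions.* The large cells form a tree with at most $n=\lfloor|D|/a\rfloor$ leaves. By (3.6), for $K$ large, its depth is at most $KM$ except with probability $e^{-xM^2}$.

Given the loops, $n$ independent uniform points of $D$ hit every leaf with probability at least $(a/|D|)^n$. So it suffices to work on the event that every large cell meets a deterministic set $Z$ of $n$ points, provided our bounds are uniform in $Z$.

Fix a small $\eta>0$, and let $m=\lfloor\eta M\rfloor$ and $j_0=\lceil2K/\eta\rceil$. By Lemma 3.3 and Corollary 3.4, we can choose $R$ so that, except with probability $e^{-xM^2}$, the following holds for all $j\le j_0+1$ and $z\in Z$:
$$Z\cap U_z^{(j+1)m}\subset\mathcal B_{U_z^{jm}}(z,R),\qquad\big|U_z^{(j+1)m}\setminus\mathcal B_{U_z^{jm}}(z,R)\big|\le\frac1{n(j_0+1)}. \tag{4.3}$$

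Define radii backwards from $R_{j_0}=R$. Given $R_j$, choose $R_j^+$ so that replacing $\mathbb D$ by $\operatorname{int}\mathcal B_{\mathbb D}(0,R_j^+)$ multiplies the capacity of any $A\subset\mathcal B_{\mathbb D}(0,R_j)$ by at most $1+\eta$. A radial quasiconformal stretch shows that this is possible. Then set $R_{j-1}=R_j^++R+1$.

*Step 2: The total capacity.* Let
$$\mathcal C=\sum_{j\le j_0}\ \sum_U\ \max_{z\in Z\cap U}\operatorname{cap}\big(\mathcal B_{U_z^{(j+1)m}}(z,R_j);U\big),$$
where $U$ ranges over the cells of generation $jm$ which meet $Z$. Each term is bounded by a constant, and the number of terms is bounded. Proposition 3.2(i) and renewal therefore give $\mathbb E\exp(\pi m^2\mathcal C/\kappa)=e^{o(M^2)}$. So except with probability $e^{-(x/(1+\eta)+o(1))M^2}$,
$$(1+\eta)\,\frac\pi\kappa\,\frac{m^2}{M^2}\,\mathcal C\le x. \tag{4.4}$$

*Step 3: The rings.* Call a large cell $U$ of generation $jm$ *good* if it has exactly one large descendant in each of the next $2m$ generations. The tree has at most $2n$ leaves and branch points. So at most $4n$ large cells whose generation is a multiple of $m$ fail to be good.

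For good $U$, let $U'$ and $U''$ be its large descendants $m$ and $2m$ generations later. Pick $z\in Z\cap U''$, and put
$$A_U=\mathcal B_{U'}(z,R_j),\qquad\Omega_U=\operatorname{int}\mathcal B_U(z,R_j^+).$$
These rings are disjoint. This is clear for disjoint cells. If $V\subsetneq U$ is good, then $V\subset U'$, and its chosen point lies in $U''$. By (4.3), that point is within $d_{U'}$-distance $R$ of $z$. Hence
$$\bar\Omega_V\subset\mathcal B_{U'}(z,R^+_{j+1}+R)\subset\operatorname{int}A_U.$$

Let $My_U$ be the total weight of the $m$ large descendants of $U$ down to $U'$, and let $f=\sum y_Uu_U$. Then $b_U\le m/M$, so $J(f)\le x$ by (4.4).

The contribution of these $m$ cells to $F_a$ differs from $My_Uu_U$ by at most $m\mathbf 1_{U\setminus A_U}$. Each point lies in $U\setminus U''$ for at most two good cells, and $\sum_U|U''\setminus A_U|\le1$ by (4.3). Adding the blocks below the cells which are not good, we obtain
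$$\|F_a/M-f\|_1\le\eta\,(2|D|+1+4n|D|).$$
Letting $\eta\to0$ completes the proof. ∎

### 4.2 Lower bound

For a ring function $f$, let $e(f)=\sum|y_i|\,|\Omega_i\setminus A_i|$.

**Proposition 4.2.** *Let $f$ be a ring function of finite cost, and let $\Omega\subset D$ be a simply connected domain containing every $\bar\Omega_i$. Let $t>0$ and $0<a<\min|A_i|$. For a CLE in $U$, uniformly over $\Omega\subset U\subset D$,*
$$\mathbb P\big[\|F_a/M-f\|_1\le e(f)+t\big]\ge e^{-(J(f)+o(1))M^2}.$$

*Proof.* By (3.6), for CLEs in any family of disjoint subdomains of $D$, the expected total area of the large cells of positive generation is bounded by a constant depending on $a$. With probability tending to $1$, such a family contributes $o(M)$ to $\|F_a\|_1$. This settles the case of no rings, and we proceed by induction on their number.

Suppose first that there are at least two outermost rings. Divide the rings into two nonempty families, contained in the interiors of disjoint closed Jordan domains $A',A''\subset\Omega$. Apply Lemma 3.5(ii), and then the induction hypothesis in the two resulting domains. The revealed loops and the other domains contribute $o(M)$.

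Now suppose there is a single outermost ring $(A_1,\Omega_1)$. Fix $\eta>0$ and $z\in\operatorname{int}A_1$. Put $m=\lfloor b_1M\rfloor$ and $V_k=U_z^{k+1}$. For any $R$, Lemma 3.5(i) applied to $\Omega_1$ shows that, with probability bounded below,
$$A_1\subset V_0,\qquad\operatorname{cap}(A_1;V_0)\le\operatorname{cap}(A_1;\Omega_1)+\eta,\qquad\mathcal B_{V_0}(z,R)\subset\Omega_1.$$
Given such a $V_0$, Proposition 3.2(ii) shows that $A_1\subset V_m$ with probability at least
$$\exp\Big(-\frac\pi\kappa b_1^2\big(\operatorname{cap}(A_1;\Omega_1)+\eta+o(1)\big)M^2\Big).$$
If $R$ is large, Corollary 3.4 shows that the event $|V_{\lceil\eta M\rceil}\setminus\Omega_1|>\eta$ has much smaller probability, so we may exclude it.

The number $y_1/b_1$ belongs to $\operatorname{supp}\mu$. At a further cost $e^{-O(M)}$, we require the weights of $V_1,\dots,V_m$ to be within $\eta$ of it. These cells are large, and
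$$\Big\|\frac1M\sum_{k=1}^m\xi_{V_k}\mathbf 1_{V_k}-y_1u_1\Big\|_1\le|y_1|\,|\Omega_1\setminus A_1|+O(\eta).$$
The cells branching off this chain are disjoint, so together with their descendants they contribute $o(M)$. The remaining rings lie in $\operatorname{int}A_1\subset V_m$, and the induction hypothesis applies to the independent CLE in $V_m$. Now let $\eta\to0$. ∎

*Proof of the large deviation principle in Theorem 1.1.* By Remark 3.9 we may assume $\varepsilon(M)>0$. By Proposition 3.8(i) and (3.10), for each $t>0$,
$$\lim_{a\to0}\limsup_{M\to\infty}M^{-2}\log\mathbb P\big[\|h_{\varepsilon(M)}-F_a\|_{H^{-s}}>tM\big]=-\infty.$$
Also $\|\cdot\|_{H^{-s}}\le C\|\cdot\|_1$. So Proposition 4.1 shows that $h_{\varepsilon(M)}/M$ lies outside a given neighborhood of the compact set $\{I_\mu\le x\}$ with probability at most $e^{-(x+o(1))M^2}$. This is the upper bound.

Cutting each ring along level lines of its potential into $k$ rings of equal height changes neither $f$ nor $J(f)$, and it divides $e(f)$ by $k$. Shrinking the new rings slightly makes them disjoint. So every ring function is approximated, in $L^1$ and in cost, by ring functions with $e(f)$ small. Proposition 4.2 now gives the lower bound. ∎

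### 4.3 The rate function

In cases (i) and (ii), $J(f)=\frac{\pi}{\kappa\alpha^2}\int|\nabla f|^2$ whenever it is finite. So $I_\mu$ is at least this energy.

*Proof of Theorem 1.1(i).* By density it suffices to bound $I_\mu(f)$ for $f\in C_c^\infty(D)$. By Sard's theorem, all but measure $\eta$ of the range of $f$ is covered by finitely many disjoint closed intervals of regular values, each of length at most $\eta$. Their preimages are finite unions of disjoint rings.

Give each ring a height $y_i$ equal to the value of $f$ on its inner boundary minus the value on its outer boundary. The resulting ring function is uniformly within $2\eta$ of $f$. By the Dirichlet principle, its energy is at most that of $f$. ∎

*Proof of Theorem 1.1(ii).* Suppose $I_\mu(f)<\infty$. Then $f$ is a weak $H_0^1$ limit of ring functions $f_n$ with positive heights. For $t>0$, the set $\{f_n>t\}$ has connected complement. Along a subsequence, these complements converge in the Hausdorff sense to the complement of an open set $O_t\subset D$. The components of $O_t$ are simply connected, and $f\ge t$ a.e. on $O_t$.

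Šverák's theorem [Šve93] (see also [HP18, Chapter 3]) implies that, for planar open sets with connected complements converging in this sense, weak limits of $H^1_0$ functions lie in $H_0^1$ of the limit set. Hence $(f-t)^+\in H_0^1(O_t)$, and $f$ has no pits.

Conversely, suppose $f$ has no pits. For $t<t'$, quasi-everywhere we have $f\le t$ off $O_t$ and $f\ge t'$ on $O_{t'}$. The complement of $O_t$ is connected, so it has positive capacity near each of its points. Therefore $O_{t'}\subset O_t$.

Fix $a,\eta>0$. The components of the sets $O_{j\eta}$, $j\ge1$, with area greater than $a$ form a finite forest with at most $n=|D|/a$ leaves. Keep those vertices $U$ which have exactly one child $U'$, and put $g=\eta\sum\mathbf 1_{U'}$. Then $0\le g\le f$. If $z$ lies in a component of $O_t$ of area greater than $a$, then $g(z)\ge t-(n+2)\eta$. So $g\to f$ in $L^1$ as $\eta\to0$ and then $a\to0$.

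Working from the highest level down, choose a ring $(A,\Omega)$ for each kept $U$, say of level $j$. Take $A\subset U'$ to contain almost all the area of $U'$, and to contain in its interior the rings already chosen in $U'$. The function $f_j=\min((f-j\eta)^+,\eta)$ restricts to an element of $H^1_0(U)$ and equals $\eta$ on $U'$. Hence
$$\eta^2\operatorname{cap}(A;U)\le\int_U|\nabla f_j|^2.$$
Take $\Omega$ with $\bar\Omega\subset U$ and $\operatorname{cap}(A;\Omega)$ arbitrarily close to $\operatorname{cap}(A;U)$.

These rings are disjoint. Since the sets $U\setminus U'$ are disjoint, the ring function $\eta\sum u$ is within $2\eta|D|$ of $g$ in $L^1$. Its energy exceeds $\sum_j\int|\nabla f_j|^2\le\int|\nabla f|^2$ by an arbitrarily small amount. ∎

## 5 Thick points and entropic repulsion

*Proof of Theorem 1.3.* Let $r=2^{-j}$, and let $w\in(r/10)\mathbb Z^2$ satisfy $B(w,2r)\subset D$. Apply Proposition 3.8(ii) and (3.10) after rescaling, with $M^2=3j$, and let $\varepsilon\to0$. Except with probability $e^{-3j}$,
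$$|\langle h(w+r\,\cdot)-h_{2r}(w),\varphi\rangle|\le C\sqrt j\,\|\varphi\|_{H^2}\qquad\text{for all }\varphi\in C_c^\infty(\mathbb D).$$
By (2.5), a sum of $k$ independent copies of $T$ is at most $\log64$ with probability at most $C^ke^{-ck^2}$. So, except with probability $e^{-3j}$, we also have $\mathcal N_w(r/8)-\mathcal N_w(2r)\le C\sqrt j$. There are $O(4^j)$ points $w$. By the Borel–Cantelli lemma, both bounds hold for all $w$ once $j$ is large.

Given $z\in K$ and small $\varepsilon$, choose $r$ with $r/4\le\varepsilon<r/2$, and choose $w$ with $|w-z|\le r/8$. The rescaled mollifier is supported in $\mathbb D$ and has bounded $H^2$ norm. So $|\bar h_\varepsilon(z)-h_{2r}(w)|\le C\sqrt j$.

Finally, $B(w,r/8)\subset B(z,\varepsilon)\subset B(w,2r)$. The second bound and (3.8) therefore give $|h_\varepsilon(z)-h_{2r}(w)|\le C\sqrt j$. ∎

For the rest of this section the weights are fair signs. For $q\geq 0$, let $\lambda(q)\le0$ solve $\Lambda_\kappa(\lambda(q))+\log\cosh q=0$. Define $\gamma$ on $[0,\infty)$ and the constant $\chi>0$ by
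$$\gamma(y)=\sup_{q\ge0}\,(qy+\lambda(q)),\qquad\gamma(\chi)=2. \tag{5.1}$$
By the minimax argument in the proof of [MWW16, Theorem 1.2], $\gamma(y)$ is the minimum, over loop densities, of the exponent in [MWW16, Theorem 5.1]. That theorem gives the following fact. For $0<y<\chi$, there is almost surely a point $w$ at which
$$\frac{\mathcal S_w(r)}{\log(1/r)}\to-y\quad\text{and}\quad\frac{\mathcal N_w(r)}{\log(1/r)}\text{ converges}\qquad\text{as }r\to0. \tag{5.2}$$

*Proof of Theorem 1.4.* Put $M=\log(1/\varepsilon)$.

*Lower bound.* Let $y>\chi$, and let $A^+\subset D$ be a closed Jordan neighborhood of $A$. By Theorem 1.2, the first $m=\lceil yM\rceil$ loops around a point of $A$ all surround $A^+$ and have weight $+1$ with probability
$$\exp\big(-(\tfrac\pi\kappa y^2\operatorname{cap}(A^+;D)+o(1))M^2\big).$$

Choose $q$ with $qy+\lambda(q)>2$. Along the subsequent loops around a fixed point, with log conformal radius increments $T_k$, the process $\exp(-q\sum\xi_k+\lambda(q)\sum T_k)$ is a martingale. So the probability that $\sum\xi_k$ falls below $-yM$ while the conformal radius is at least $\varepsilon/2$ is $O(\varepsilon^{qy+\lambda(q)})=o(\varepsilon^2)$.

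Every cell containing a ball of radius $\varepsilon$ has conformal radius at least $\varepsilon/2$ at some point of $(\varepsilon/2)\mathbb Z^2$. By a union bound, $\mathcal S(\varepsilon)\ge0$ on $A$ with conditional probability tending to $1$. Now let $y\downarrow\chi$ and $A^+\downarrow A$.

*Upper bound.* Call an event *negligible* if its probability is $O(e^{-xM^2})$ for every $x$. Fix $0<y<y'<\chi$ and a small $\eta>0$ with $(1-\eta)y'>y$. Let $b=M^{-3}$, and let $V_z$ be the first cell around $z$ of area at most $b$.

We first show that most of these cells are not too thin. Apply Lemma 3.7, stopping at $V_z$, with $\delta=M^{-C'}$ for a large constant $C'$. By (3.11) with $a=b$, we have $\|k_z\|_{L^{M^2}}=o(M)$. Hence $\|\int\ell_z\,dz\|_{L^{M^2}}=o(M)$. If $\operatorname{CR}(z;D)\ge\delta$ and $\operatorname{CR}(z;V_z)<\varepsilon^\eta$, then $\ell_z\ge\eta M/2$. So outside a negligible event,
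$$|\{z:\operatorname{CR}(z;V_z)<\varepsilon^\eta\}|\le\eta. \tag{5.3}$$

Suppose that (5.3) holds, and that $F_b\le yM$ on a subset of $\operatorname{int}A$ of area $3\eta$. Then, for large $M$, there are at least $\eta M^3$ distinct cells $V_z$ for which
$$z\in A,\qquad\operatorname{dist}(z,\partial A)\ge b^{1/4},\qquad\operatorname{CR}(z;V_z)\ge\varepsilon^\eta,\qquad F_b(z)\le yM.$$

For such a cell, let $\phi:(\mathbb D,0)\to(V_z,z)$ be conformal. Fix $\eta'>0$. There are constants $r_0<1$ and $r_1>0$ such that, with probability at least $1/2$, the pulled back CLE has a point $w\in B(0,r_0)$ at which both ratios in (5.2) are within $\eta'$ of their limits for all $r\le r_1$.

By Koebe's theorems, $\phi(w)\in A$ and $|\phi'(w)|\ge c\varepsilon^\eta$. Moreover, the preimage of $B(\phi(w),\varepsilon)$ lies between two balls about $w$ of radius comparable to $\varepsilon/|\phi'(w)|$. Therefore
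$$\mathcal S_{\phi(w)}(\varepsilon)\le yM-(1-\eta)y'M+O(\eta'M)<0$$
if $\eta'$ is small. These trials are conditionally independent, so all of them fail with probability at most $2^{-\eta M^3}$. Thus, outside a negligible event, $\mathcal S(\varepsilon)\ge0$ on $A$ implies that $F_b\ge yM$ on all of $\operatorname{int}A$ except a set of area $3\eta$.

Fix $x<\frac\pi\kappa y^2\operatorname{cap}(A;D)$. By (3.6), as in the proof of Proposition 3.8, the $L^{M^2}$ norm of $\|F_b-F_a\|_1$ is at most $(C\sqrt a+o(1))M$. Take $a$ small and apply Proposition 4.1. Except with probability $e^{-(x+o(1))M^2}$, the function $F_b/M$ is then within $\eta$ in $L^1$ of the compact set $\{I_\mu\le x\}$.

For small $\eta$, these two conclusions are incompatible. Otherwise, compactness would give $f\in H_0^1(D)$ with $f\ge y$ on $\operatorname{int}A$ and $\frac\pi\kappa\int|\nabla f|^2\le x$, contradicting the choice of $x$. ∎

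## 6 Further questions

Our results concern the continuum. For a lattice model of mesh $\varepsilon$ which converges to CLE, does Theorem 1.1 hold throughout the range $1\ll M\ll1/\varepsilon$?

When $\alpha_+$ and $\alpha_-$ are positive and different, we have only the variational formula (4.2). Is there a simple description of $I_\mu$ in this case? What are the speed and the rate function for unbounded weights?

For fair signs and $\kappa<4$, is $\mathbb Ee^{\langle h,\varphi\rangle}$ bounded, for every $\varphi$, by the corresponding expectation for the Gaussian field with action (1.1)?

## Notation

- $\mathcal N_z(\varepsilon)$, $\mathcal S_z(\varepsilon)$: the number and total weight of the loops surrounding $B(z,\varepsilon)$.
- $h_\varepsilon$, $h$, $\bar h_\varepsilon$: the centered weighted count, the nesting field, and its mollification.
- $\nu$, $\alpha_\pm$, $\chi$: the typical nesting rate, the extreme weights, and the maximal signed growth rate.
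- $U_z^k$: the cell of generation $k$ containing $z$.
- $d_U$, $\mathcal B_U$, $G_U$, $\operatorname{CR}$, $\operatorname{cap}$: hyperbolic distance, hyperbolic ball, Green function, conformal radius, and capacity.
- $F_a$: the contribution of the cells of area greater than $a$.
- $J$, $I_\mu$: the cost of a ring function and the rate function.
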